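\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ph}{{\varphi}}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Bound states and absolutely continuous spectrum\\ for Schr\"odinger operators on $\Z^d$ and $\R^d$}
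\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Schr\"odinger operator on $\Z^d$, $d\ge2$, has absolutely continuous spectrum of infinite multiplicity on the whole band of the Laplacian if its bound states have a finite moment of some order $\gamma<d/2$. We also prove a counterpart in $\R^d$ and show that it fails for $\gamma=d/2$.
\end{abstract}

\section{Introduction}

At the edge of its spectrum a Schr\"odinger operator is governed by positivity. On graphs, the criticality theory of Keller, Pinchover and Pogorzelski \cite{KPP} relates the absence of spectrum below a given energy to positive supersolutions, Hardy inequalities and the Green function. One would like to know how much such information says about the interior of the spectrum, where solutions oscillate.

In one dimension it says a great deal. The sum rules of Killip and Simon \cite{KS} tie the absolutely continuous spectrum to the bound states. Damanik and Killip \cite{DK} showed that a half-line operator without bound states has purely absolutely continuous spectrum, see also \cite{DKS}. Damanik and Remling \cite{DR} identified $1/2$ as the largest order of an eigenvalue moment whose finiteness guarantees absolutely continuous spectrum on the half-line.

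Less is known in higher dimensions. In $\R^d$, Safronov derived absolutely continuous spectrum from the absence of bound states \cite{Saf06} and from a finite moment of order $1/2$ \cite{Saf23}. Related results for slowly decaying and oscillating potentials are found in \cite{Den,LNS,Saf05}. Simon's conjecture \cite{Sim} that a weighted $L^2$ bound on the potential alone suffices has recently been disproved by Becker and Yang \cite{BY}. On $\Z^d$, operators without bound states were studied in \cite{DHKS}, but to our knowledge it was open for $d\ge3$ whether they have any absolutely continuous spectrum.

Here we show that the critical order of the moment in $\R^d$ is $d/2$, and that every smaller order suffices on $\Z^d$ as well. No regularity, symmetry or rate of decay is assumed for the potential. On the lattice we determine the absolutely continuous part up to unitary equivalence.

Section~\ref{s:setup} fixes the notation, and Section~\ref{s:main} states the theorem for the lattice together with its consequences. In Section~\ref{s:agmon} we encode the bound states in an Agmon metric for which almost every ray is nearly geodesic. This metric is used in Section~\ref{s:green} to estimate the Green function at complex energies. The proofs for the lattice are completed in Section~\ref{s:proofs}. Section~\ref{s:euclid} treats $\R^d$ and the optimality of the exponent.

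\section{Set up}\label{s:setup}

\subsection{Operators and forms}
Throughout, $d\ge2$. For $x,y\in\Z^d$ we write $x\sim y$ if $|x-y|=1$, and we put $n(x):=x_1+\dots+x_d$. The Laplacian on $\ell^2(\Z^d)$ and its form are
\[
Lf(x):=\sum_{y\sim x}(f(x)-f(y)),\qquad h_0(f):=\sum_{x}\sum_{j=1}^d|f(x+e_j)-f(x)|^2 .
\]
The spectrum of $L$ is $[0,4d]$ and it is purely absolutely continuous. A \emph{potential} is a bounded real function $q$, and we set $H:=L+q$. A function $w$ is identified with the form $w(f):=\sum_x w(x)|f(x)|^2$. For finite $Y\subset\Z^d$, let $\nu_Y$ be the matrix valued spectral measure of $H$ for the vectors $1_{\{y\}}$, $y\in Y$, and let $\nu_Y'$ be the density of its absolutely continuous part.

The unit sphere of $\R^d$ is denoted by $\Sp$, and $[\xi]\in\Z^d$ is the integer part of $\xi\in\R^d$. The letters $c,C$ stand for positive constants which may change from line to line.

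\subsection{Bound states}
Let $\cN(\eps)$ be the sum of the dimensions of the spectral subspaces of $L+q$ and $L-q$ for $(-\infty,-\eps)$. The \emph{moment of order} $\gamma>0$ of the bound states is
\[
S_\gamma(q):=\gamma\int_0^\infty\eps^{\gamma-1}\cN(\eps)\dd\eps=\tr(L+q)_-^\gamma+\tr(L-q)_-^\gamma .
\]
Multiplication by $(-1)^{n(x)}$ transforms $L-q$ into $4d-H$. So, $S_\gamma(q)<\infty$ means that the spectrum of $H$ outside $[0,4d]$ consists of discrete eigenvalues $E_i$, counted with multiplicity, such that
\[
\sum_i\operatorname{dist}(E_i,[0,4d])^\gamma<\infty .
\]
In Sections~\ref{s:agmon} and~\ref{s:euclid} we use $H$, $h_0$, $w(f)$, $\cN$ and $S_\gamma$ also in $\R^d$, with $L=-\Delta$ and with integrals in place of sums.

\section{Absolutely continuous spectrum on the lattice}\label{s:main}

\begin{thm}[Bound states and absolutely continuous spectrum]\label{t:main}
Let $q$ be a potential on $\Z^d$ such that $S_\gamma(q)<\infty$ for some $0<\gamma<d/2$.
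\begin{itemize}
\item[(a)] For every finite nonempty $Y\subset\{x\in\Z^d\mid n(x)=0\}$ and every compact interval $I\subset(0,4d)\setminus\{2d\}$,
\[
\int_I\log\det\nu_Y'(E)\dd E>-\infty .
\]
\item[(b)] The absolutely continuous spectrum of $H$ has infinite multiplicity almost everywhere on $[0,4d]$, and the absolutely continuous part of $H$ is unitarily equivalent to $L$.
\end{itemize}
\end{thm}

The first consequence is phrased in the language of criticality theory.

\begin{cor}[Positive supersolutions]\label{c:super}
Assume that there are strictly positive functions $u_\pm$ on $\Z^d$ with $(L\pm q)u_\pm\ge0$ outside a finite set. Then the conclusions of Theorem~\ref{t:main} hold. The same is true if $\sigma(H)\subseteq[0,4d]$.
\end{cor}

For $d=2$ the Laplacian is critical, and $\sigma(H)\subseteq[0,8]$ forces $q=0$. For $d\ge3$ there are many potentials without bound states, and they need not tend to zero, see \cite{DHKS}.

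\begin{cor}[Oscillating and random potentials]\label{c:osc}
Let $1\le p<d$. The conclusions of Theorem~\ref{t:main} hold
\begin{itemize}
\item[(a)] if $q(x)=q_0(x)+\sum_j(Q_j(x)-Q_j(x-e_j))$ with real $q_0\in\ell^p$ and $Q_j\in\ell^{2p}$,
\item[(b)] almost surely if $q(x)=X_xu(x)$, where $u\in\ell^{2p}$ is real and the $X_x$ are independent, uniformly bounded real random variables with mean zero.
\end{itemize}
\end{cor}

In contrast to \cite{DK}, the absence of bound states does not exclude singular spectrum.

\begin{pro}[Embedded eigenvalue]\label{p:embedded}
For every $d\ge3$ there is a potential on $\Z^d$ such that $\sigma(H)=[0,4d]$ and $2d$ is an eigenvalue of $H$.
\end{pro}

\begin{rem}
(a) We prove that the range $\gamma<d/2$ is optimal only in $\R^d$, see Theorem~\ref{t:euclid}. We do not know whether it is optimal on $\Z^d$.

(b) Euclidean relatives of Corollary~\ref{c:osc}~(a) are due to Denisov \cite{Den}, for potentials of divergence form with a pointwise decay rate, and to Laptev, Naboko and Safronov \cite{LNS}, for oscillating potentials in $L^{d+1}$. For random potentials on $\Z^2$ bounded by $C|x|^{-1/2-\eps}$, Bourgain \cite{Bou} proved more than Corollary~\ref{c:osc}~(b), namely existence and completeness of wave operators away from the edges and the center of the band.

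(c) The strategy of bounding the amplitude of the Green function at complex energies and passing to the real axis by subharmonicity is taken from \cite{Den}. Localizing bound states in regions of their natural size goes back to \cite{DR}, and the length scale in Lemma~\ref{l:scale} is modelled on the auxiliary function of Shen \cite{Shen}. We use exponential weights as in Agmon \cite{Ag} and Combes--Thomas \cite{CT}. The new ingredients are Lemma~\ref{l:rays}, which produces the exponent $d/2$, and Lemma~\ref{l:coercive}, which makes up for the missing rotational symmetry of the lattice.
\end{rem}

\section{The Agmon metric of the bound states}\label{s:agmon}

In this section $q$ is a potential on $\Z^d$ or on $\R^d$ with $S_\gamma(q)<\infty$ and $\gamma<d/2$. Since $q$ is bounded, we may increase $\gamma$. So, we assume $\gamma>1/2$ and put
\[
p:=\gamma+\frac d2\in\Big(\frac{d+1}{2},\,d\Big).
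\]

\subsection{A local length scale}
We first replace the bound states by a slowly varying weight.

\begin{lem}[Length scale]\label{l:scale}
There are $C_0>0$ and a $1$-Lipschitz function $\ell$ on $\R^d$ with $\inf\ell>0$, $\ell(\xi)\to\infty$ as $|\xi|\to\infty$, and $\int\ell^{-2p}<\infty$, such that $W:=C_0\ell^{-2}$ satisfies
\begin{equation}\label{e:form}
|q(f)|\le h_0(f)+W(f)
\end{equation}
for all $f$ in the domain of $h_0$.
\end{lem}

\begin{proof}
Call an open ball of radius $r$ \emph{good} if $|q(f)|\le h_0(f)+r^{-2}\|f\|^2$ for all $f$ supported in it. A ball contained in a good ball is good, and so is every ball with $r^{-2}\ge\|q\|_\infty$. Hence,
\[
\ell(\xi):=\sup\{r\le1+|\xi|\mid B_r(\xi)\text{ is good}\}
\]
is $1$-Lipschitz and $\ell_0:=\inf\ell>0$.

If $\ell(\xi)<r$, then $|\xi|<r$ or $B_r(\xi)$ is not good. Functions supported in balls of radius $r$ with $(2r+2)$-separated centers are orthogonal, also with respect to the forms $h_0\pm q$. By the min-max principle, at most $\cN(r^{-2})$ such balls fail to be good. Therefore, the set $\{\ell<r\}$ has volume at most $Cr^d(1+\cN(r^{-2}))$ for $r\ge\ell_0$, and
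\[
\int\ell^{-2p}\le C\int_{\ell_0}^\infty r^{-2\gamma-1}(1+\cN(r^{-2}))\dd r<\infty .
\]
Since $\ell$ is Lipschitz, this also gives $\ell\to\infty$.

Take a real $\ph\in C_c^\infty(B_{1/4}(0))$ with $\int\ph^2=1$ and let $\ph_\xi(x):=\ell(x)^{-d/2}\ph((x-\xi)/\ell(x))$. Then $\int\ph_\xi(x)^2\dd\xi=1$ and $\int|\nabla_x\ph_\xi(x)|^2\dd\xi\le C\ell(x)^{-2}$. As $\ell$ changes by a bounded factor along an edge, we also have $\int(\ph_\xi(x)-\ph_\xi(y))^2\dd\xi\le C\ell(x)^{-2}$ for $x\sim y$. Expanding the squares yields in both settings
\[
\int h_0(\ph_\xi f)\dd\xi\le h_0(f)+C\ell^{-2}(f).
\]
If $\ph_\xi(x)\neq0$, then $|x-\xi|\le\ell(\xi)/3$ and $\ell(x)\le4\ell(\xi)/3$. So, $\ph_\xi f$ is supported in the good ball $B_{\ell(\xi)/2}(\xi)$. Integrating the resulting inequality over $\xi$ proves \eqref{e:form}.
\end{proof}

\subsection{Rays are nearly geodesic}
Given $K>0$, we define
\begin{equation}\label{e:rho}
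w:=\min\{1/8,\,K\ell^{-2}\},\qquad \rho(\xi):=\inf_\Gamma\int_\Gamma(1-w)\dd s,
\end{equation}
where $\Gamma$ runs over the polygonal paths in $\R^d$ from $0$ to $\xi$. Clearly, $\frac78|\xi|\le\rho(\xi)\le|\xi|$ and $|\nabla\rho|\le1-w$ almost everywhere. The bound states create shortcuts in this metric. The next lemma shows that in almost every direction they save only a bounded amount.

\begin{lem}[Rays]\label{l:rays}
The function $\rho^*(\omega):=\sup_{t>0}(t-\rho(t\omega))$ is integrable over $\Sp$.
\end{lem}

\begin{proof}
Let $a:=2p-d-1\in(0,d-1)$ and fix $\eta\in(0,1)$ such that $2\zeta:=(1-\eta)(d-1)-(1+\eta)a>0$. For $B\in\{1,2,4,\dots\}$ and $r\ge B$ put $R:=B(r/B)^{(1+\eta)/2}$, so that $\sqrt{Br}\le R\le r$. Let $\Sigma_B(r,\omega)$ be the surface integral of $\ell^{-2p}$ over $\{\xi\mid |\xi|=r,\ |\xi-r\omega|\le3R\}$. We claim that
\begin{equation}\label{e:wbound}
w(\xi)\le\frac\eta8\Big(\frac Br\Big)^{1+\eta}+C\Big(\frac rB\Big)^{(1+\eta)a/2}\Sigma_B(r,\omega)
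\quad\text{if } |\xi|=r,\ |\xi-r\omega|\le2R .
\end{equation}
Indeed, if $w(\xi)$ exceeds the first term, then $\ell(\xi)\le C(r/B)^{(1+\eta)/2}\le CR$. The points of the sphere of radius $r$ within distance $\min\{\ell(\xi),R\}$ of $\xi$ then have area at least $c\ell(\xi)^{d-1}$, and $\ell\le2\ell(\xi)$ there. Thus, $\Sigma_B\ge c\ell(\xi)^{d-1-2p}$ and $w(\xi)\le C\ell(\xi)^{a}\Sigma_B$, which proves the claim.

Let $Z(\omega)$ be obtained by integrating the last term of \eqref{e:wbound} over $r\ge B$ and summing over $B$. For a given $\xi$ with $|\xi|=r$, the directions $\omega$ with $|\xi-r\omega|\le3R$ have measure at most $C(R/r)^{d-1}$. Hence, by Fubini's theorem,
\[
\int_\Sp Z\dd\omega\le C\int\ell(\xi)^{-2p}\sum_{B\le|\xi|}\Big(\frac B{|\xi|}\Big)^\zeta\dd\xi<\infty .
\]

Now let $\Gamma$ be a path from $0$ to $t\omega$ of length $t+b$, and choose $B$ with $b\le B\le2b+1$. For $r\le t$, let $\xi_r$ be the first point of $\Gamma$ with $|\xi_r|=r$. The rest of the path has length at most $t+b-r$. This gives $\omega\cdot\xi_r\ge r-b$ and, therefore, $|\xi_r-r\omega|^2\le2Br$. The running maximum of $\min\{|\Gamma|,t\}$ is a $1$-Lipschitz function of arc length which increases from $0$ to $t$. So, a change of variables and \eqref{e:wbound} yield
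\[
\int_\Gamma w\dd s\le\frac b8+\int_0^tw(\xi_r)\dd r\le\frac b8+\frac B8+\frac B8+Z(\omega)\le b+1+Z(\omega).
\]
We conclude that $\rho^*\le1+Z$.
\end{proof}

\section{The Green function at complex energies}\label{s:green}

In this section we work on $\Z^d$ under the assumptions of Theorem~\ref{t:main}. We divide the Green function by the exponential factor of the free Green function and bound the remaining amplitude in a narrow cone around the diagonal.

We parametrize the energy by
\[
E=E(z):=2d-d(z+z^{-1}),\qquad z=\mathrm e^{-\tau+\mathrm ik},
\]
so that $\Im E=2d\sinh\tau\sin k$, and $E=2d(1-\cos k)$ for $\tau=0$. Fix $Y$ as in the theorem and a compact interval $J\subset(0,\pi)\setminus\{\pi/2\}$. Choose $r_0\le1/2$ such that $|E(z)|\ge\|H\|+1$ for $0<|z|\le r_0$, and let
\[
\cK:=\{|z|\le r_0\}\cup\{r\mathrm e^{\mathrm ik}\mid 0\le r\le1,\ k\in J\},\qquad
\cK':=\{z\in\cK\mid r_0/2\le|z|<1\}.
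\]
For $z\in\cK'$ we have $\tau\le C$, and $G_z:=(H-E(z))^{-1}$ satisfies $\|G_z\|\le C/\tau$. All constants below are uniform in $z\in\cK'$.

\subsection{The phase}
Let $\mathbf 1:=(1,\dots,1)$ and
\[
\cC_\delta:=\Big\{\xi\in\R^d\setminus\{0\}\ \Big|\ \Big|\frac\xi{|\xi|}-\frac{\mathbf 1}{\sqrt d}\Big|<\delta\Big\},\qquad \theta(\xi):=\frac{d}{n(\xi)}\,\xi .
\]
We take $\delta$ so small that $1/2\le\theta_j\le2$ on $\cC_{3\delta}$. Functions of $\theta$ are regarded as functions on $\cC_{3\delta}$ which are homogeneous of degree zero.

\begin{lem}[Phase]\label{l:phase}
For small $\delta>0$ there are functions $\beta_j(z,\theta)$, holomorphic in $z$ near $\cK$, with $\mathrm e^{\beta_j(0,\theta)}=\theta_j$, and a function $\kappa(z,\theta)$, such that for $z\in\cK'$ the functions $\alpha_j:=\tau-\mathrm ik+\beta_j$ and $\phi(\xi):=\alpha\cdot\xi$ have the following properties on $\cC_{3\delta}$.
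\begin{itemize}
\item[(a)] We have $2\sum_j\cosh\alpha_j=2d-E$, $\kappa\sinh\alpha_j=\theta_j$, $\nabla\phi=\alpha$ and $c\le|\kappa|\le C$. The $\xi$-derivatives of $\alpha$ and $\kappa$ of order $l=1,2$ are $O(|\xi|^{-l})$.
\item[(b)] The numbers $a_j:=\Re\alpha_j$ satisfy $\tau/2\le a_j\le2\tau$.
\item[(c)] The numbers $c_j:=\Re(\kappa\cosh\alpha_j)$ satisfy $c_j^2=|\kappa|^2\sinh^2a_j+(\Re\kappa)^2$, and there is $b_0=b_0(z)$, independent of $\theta$, with
\[
|\Re\kappa|\le b_0,\qquad b_0+c\tau\le c_j\le C\tau .
\]
\end{itemize}
\end{lem}

\begin{proof}
Consider the equations
\[
\sum_j(\mathrm e^{\beta_j}+z^2\mathrm e^{-\beta_j})=d(1+z^2),\qquad \mathrm e^{\beta_j}-z^2\mathrm e^{-\beta_j}=\lambda\theta_j
\]
for $(\beta,\lambda)$. For $\theta=\mathbf 1$ they are solved by $(0,1-z^2)$. The linearized system $(1-z^2)\sum_j\dot\beta_j=0$, $(1+z^2)\dot\beta_j=\dot\lambda$ has only the trivial solution, because $z^4\ne1$ on $\cK$. By the implicit function theorem and compactness, there is a unique nearby solution for $(z,\theta)$ near $\cK\times\{\mathbf 1\}$, and it is analytic. For $z=0$ it is $\mathrm e^{\beta_j}=\theta_j$, $\lambda=1$, since $\sum_j\theta_j=d$. Put $\kappa:=2z/\lambda$. Differentiating $2\sum_j\cosh\alpha_j=2d-E$ gives $\sum_j\theta_j\nabla\alpha_j=0$. As $\theta$ is parallel to $\xi$, we get $\nabla\phi=\alpha$, and (a) follows.

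If $|z|=1$, then $(-\ov\beta,-z^2\ov\lambda)$ is a solution as well, so $\Re\beta=0$ by uniqueness. Since $\Re\beta$ also vanishes for $\theta=\mathbf 1$, we have $\Re\beta=O(\delta\tau)$ on $\cK'$. This proves (b).

With $k_j:=\Im\alpha_j$ we have $|\sinh\alpha_j|^2=\cosh^2a_j-\cos^2k_j$ and
\[
c_j=\theta_j\frac{\sinh a_j\cosh a_j}{|\sinh\alpha_j|^2},\qquad
\Re\kappa=\theta_j\frac{\sinh a_j\cos k_j}{|\sinh\alpha_j|^2}.
\]
These formulas give the identity in (c) and $c_j\le C\tau$. At $\theta=\mathbf 1$ they give $c_j-|\Re\kappa|\ge\tanh(\tau/2)$. Both $c_j$ and $\Re\kappa$ vary by $O(\delta\tau)$ on $\cC_{3\delta}$, so (c) holds for small $\delta$.
\end{proof}

From now on $\delta$ is fixed. For $y\in Y$ we define the \emph{amplitude}
\[
v(x):=\mathrm e^{\phi(x)}G_z(x,y),\qquad x\in\Z^d\cap\cC_{3\delta}.
\]

\subsection{An a priori bound}

\begin{lem}[Subexponential growth]\label{l:apriori}
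For every $\eta>0$ there is $C_\eta$ such that $|v(x)|\le C_\eta\tau^{-1}\mathrm e^{\eta\tau|x|}$ for all $x\in\Z^d\cap\cC_{3\delta}$.
\end{lem}

\begin{proof}
Let $0<\eta<1$ and freeze $\theta$, so that $\kappa$, $a_j$ and $c_j$ are constants. Let $\Phi$ be the function $(1-\eta)\,a\cdot x$, truncated at the levels $\pm R$, and let $g:=\mathrm e^\Phi G_z(\cdot,y)$. We multiply $(H-E)G_z(\cdot,y)=1_{\{y\}}$ by $\kappa\mathrm e^{\Phi}\ov g$, sum, and take real parts. This gives
\[
2\sum_jc_j\|g\|^2+(\Re\kappa)\,q(g)-\sum_{x,j}\Re\big((\kappa\mathrm e^{t}+\ov\kappa\mathrm e^{-t})\,\ov{g(x)}g(x+e_j)\big)\le\frac C\tau,
\]
where $t=\Phi(x)-\Phi(x+e_j)$. We have
\[
\tfrac12|\kappa\mathrm e^t+\ov\kappa\mathrm e^{-t}|\le c_j':=\big(|\kappa|^2\sinh^2((1-\eta)a_j)+(\Re\kappa)^2\big)^{1/2},
\]
and $|\Re\kappa|\le c_j'\le c_j-c\eta\tau$ by Lemma~\ref{l:phase}. Hence, by \eqref{e:form} for $|g|$, the left hand side is at least
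\[
c\eta\tau\|g\|^2+|\Re\kappa|\big(h_0(|g|)-|q(g)|\big)\ge\tau\sum_x(c\eta-CW(x))|g(x)|^2 .
\]
Since $W\to0$, the last bracket is at least $c\eta/2$ outside a finite set, and on this set $|g|\le C_\eta/\tau$. Thus, $\|g\|\le C_\eta/\tau$. Letting $R\to\infty$ and choosing $\theta=\theta(x)$, we find $|v(x)|\le C_\eta\tau^{-1}\mathrm e^{\eta a\cdot x}$. As $|a|\le C\tau$ and $\eta$ is arbitrary, the statement follows.
\end{proof}

\subsection{A coercivity estimate}
After multiplication by $\kappa$, the conjugated operator $\mathrm e^\phi(H-E)\mathrm e^{-\phi}$ consists of a radial transport term, a diffusion term and the potential. By Lemma~\ref{l:phase}~(c) and \eqref{e:form}, the diffusion dominates the potential up to $W$. The transport term lets us pay for $W$ with a decreasing weight.

\begin{lem}[Coercivity]\label{l:coercive}
There are $\eps\in(0,1)$, $K_0>0$ and $r_1>0$ with the following property. Let $\chi$ be any real $1$-Lipschitz function on $\R^d$, and let
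\[
\mu(\xi):=|\xi|-\chi(\xi),\qquad M:=\mathrm e^{-\eps\tau\mu},\qquad m(x):=\int_{x+[0,1)^d}M\dd\xi .
\]
Then, for all $f\in\ell^2(\Z^d,m)$ supported in $\cC_{2\delta}\cap\{|x|\ge r_1\}$,
\begin{equation}\label{e:coercive}
\Re\sum_x m\kappa\ov f\,\mathrm e^{\phi}(H-E)(\mathrm e^{-\phi}f)
\ge\frac{\eps\tau}2\int\Big(1-|\nabla\chi|-\frac{K_0}{\ell^2}-\frac{K_0}{\tau^2|\xi|^2}\Big)M\,|f([\xi])|^2\dd\xi .
\end{equation}
\end{lem}

\begin{proof}
Choose $r_1$ so large that the $d$-neighborhood of $\cC_{2\delta}\cap\{|\xi|\ge r_1\}$ lies in $\cC_{3\delta}\cap\{|\xi|\ge1\}$. The constants in this proof do not depend on $\eps$ or $\chi$. Since $|\nabla\mu|\le2$, the weights $M$ and $m$ change by a bounded factor over bounded distances. So, both sides of \eqref{e:coercive} are bounded forms on $\ell^2(\Z^d,m)$, and we may assume that $f$ has finite support.

We write edges as $e=(x,x')$ with $x'=x+e_j$, and define
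\begin{gather*}
P:=\sum_em(x)|f(x')-f(x)|^2,\qquad P_W:=\sum_xmW|f|^2,\qquad R:=\sum_x\frac{m|f|^2}{|x|^2},\\
T:=\sum_e(m(x)-m(x'))\,\theta_j(x)|f(x)|^2,\qquad
V:=\sum_e\frac{(m(x)-m(x'))^2}{m(x)}\big(|f(x)|^2+|f(x')|^2\big).
\end{gather*}

\emph{Step 1: The free part.} Let $\phi_e:=\phi(x')-\phi(x)$ and $\psi:=m\kappa$. For the two edges at $x$ in direction $j$ we have $\phi_e=\alpha_j(x)\pm\frac12\partial_j\alpha_j(x)+O(|x|^{-2})$. Hence, $\sum_{e\ni x}\cosh\phi_e=2d-E+O(|x|^{-2})$. The sum on the left of \eqref{e:coercive} therefore equals $\sum_x\psi q|f|^2+\sum_eI_e+O(R)$, where
\[
I_e:=\psi(x)\ov{f(x)}\big(f(x)\cosh\phi_e-\mathrm e^{-\phi_e}f(x')\big)+\psi(x')\ov{f(x')}\big(f(x')\cosh\phi_e-\mathrm e^{\phi_e}f(x)\big).
\]
With $N_e:=(|f(x)|+|f(x')|)\,|f(x')-f(x)|$, this can be rearranged as
\begin{align*}
I_e={}&\psi(x)\Big(|f(x')-f(x)|^2\cosh\phi_e+2\mathrm i\Im\big(\ov{f(x)}f(x')\big)\sinh\phi_e\Big)\\
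&+(\psi(x)-\psi(x'))\big(|f(x)|^2\sinh\phi_e+O(N_e)\big).
\end{align*}
Since $\kappa(x)\sinh\phi_e=\theta_j(x)+O(|x|^{-1})$ and $\theta_j$ is real, the first line has real part
\[
m(x)c_j(x)|f(x')-f(x)|^2+O(m(x)N_e/|x|).
\]
In the second line we use
\[
(\psi(x)-\psi(x'))\sinh\phi_e=(m(x)-m(x'))\big(\theta_j(x)+O(|x|^{-1})\big)-m(x)\frac{\theta_j\partial_j\kappa}{\kappa}(x)+O\Big(\frac{m(x)}{|x|^2}\Big).
\]
The middle term disappears upon summation over $j$, because $\theta\cdot\nabla\kappa=0$ by homogeneity. By Lemma~\ref{l:phase}~(c) and the Cauchy--Schwarz inequality,
\[
\Re\sum_eI_e\ge(b_0+c\tau)P+T-CP^{1/2}(V+R)^{1/2}-C(V+R).
\]

\emph{Step 2: The potential.} Let $\|g\|_*^2:=h_0(g)+W(g)$. By \eqref{e:form}, the Hermitian form $q$ satisfies $|\langle qg,g'\rangle|\le\|g\|_*\|g'\|_*$. For $g:=\sqrt mf$ and $g':=(\Re\kappa)g$, the product rule gives
\[
\|g\|_*\le(P+P_W)^{1/2}+V^{1/2},\qquad\|g'\|_*\le b_0\|g\|_*+CR^{1/2}.
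\]
Thus,
\[
\Big|\Re\sum_x\psi q|f|^2\Big|\le b_0(P+P_W)+C(P+P_W)^{1/2}(V+R)^{1/2}+C(V+R).
\]
We combine this with Step~1 and use $b_0\le C\tau$. It follows that the left hand side of \eqref{e:coercive} is at least
\begin{equation}\label{e:step2}
c\tau P+T-C\tau P_W-C\tau^{-1}(V+R).
\end{equation}

\emph{Step 3: The weight.} Let $V_0:=\int|\nabla\mu|^2M|f([\xi])|^2\dd\xi$. We have
\[
m(x)-m(x')=\eps\tau\int_0^1\int_{x+[0,1)^d}(M\partial_j\mu)(\xi+te_j)\dd\xi\dd t .
\]
The Cauchy--Schwarz inequality yields $V\le C\eps^2\tau^2(V_0+P)$. Moreover,
\[
T=\eps\tau\sum_j\int_0^1\int(M\partial_j\mu)(\xi)\,(\theta_j|f|^2)([\xi-te_j])\dd\xi\dd t .
\]
Here $[\xi-te_j]$ equals $[\xi]$ or $[\xi]-e_j$. So, replacing the last factor by $\theta_j(\xi)|f([\xi])|^2$ changes $T$ by at most $C\eps\tau(V_0+P)^{1/2}(P+R)^{1/2}$. Since $\theta$ is a positive multiple of $\xi$ and $|\theta|\ge1$, we have
\[
2\theta\cdot\nabla\mu=|\theta|\big(|\nabla\mu|^2+1-|\nabla\chi|^2\big)\ge|\nabla\mu|^2+1-|\nabla\chi| .
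\]
Therefore,
\[
T\ge\frac{\eps\tau}4V_0+\frac{\eps\tau}2\int(1-|\nabla\chi|)M|f([\xi])|^2\dd\xi-C\eps\tau(P+R).
\]
We insert the bounds for $T$ and $V$ into \eqref{e:step2}. The coefficients of $\tau P$ and $\tau V_0$ become $c-C\eps$ and $\eps/4-C\eps^2$, and we fix $\eps$ such that both are positive. The remaining negative terms are bounded by
\[
C\tau P_W+C\tau^{-1}R\le C\tau\int\big(\ell^{-2}+(\tau|\xi|)^{-2}\big)M|f([\xi])|^2\dd\xi .
\]
This proves \eqref{e:coercive} with $K_0=2C/\eps$.
\end{proof}

\subsection{The bound for the amplitude}

\begin{pro}[Amplitude]\label{p:amplitude}
There is a set $\Theta\subset\Sp\cap\cC_\delta$ of positive measure such that, for all $z\in\cK'$, $y\in Y$ and $t\ge r_1$,
\[
\int_{t\le|\xi|\le t+1,\ \xi/|\xi|\in\Theta}|v([\xi])|^2\dd\xi\le C\tau^{-d-3}.
\]
\end{pro}

\begin{proof}
Let $\rho$ be given by \eqref{e:rho} with $K:=4K_0$. By Lemma~\ref{l:rays}, $\rho^*$ is bounded on a set $\Theta\subset\Sp\cap\cC_\delta$ of positive measure. We use Lemma~\ref{l:coercive} with $\chi:=\frac14(\rho+\chi_1+\chi_2+\chi_3)$, where
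\[
\chi_1(\xi):=\sup_{\omega\in\Sp\cap\cC_\delta}\omega\cdot\xi,\qquad
\chi_2(\xi):=\int_0^{|\xi|}\Big(1-\frac K{\tau^2r^2}\Big)_+\dd r,\qquad
\chi_3(\xi):=\min\{|\xi|,t\}.
\]
All four functions are $1$-Lipschitz and bounded above by $|\xi|$. We have $\mu\ge(|\xi|-t)_+/4$ everywhere and $\mu\ge\delta^2|\xi|/32$ outside $\cC_{3\delta/2}$.

Let $\cD:=\{x\in\Z^d\cap\cC_{2\delta}\mid|x|\ge K_1/\tau\}$. Since $\ell\to\infty$ and $\tau\le C$, we can choose the constant $K_1$ so large that $K_1/\tau\ge r_1$ and, for almost all $\xi$ with $[\xi]\in\cD$,
\[
1-|\nabla\chi|\ge K_0\ell^{-2}+K_0(\tau|\xi|)^{-2}+\tfrac14 1_{\{|\xi|>t\}} .
\]
Let $f:=v1_\cD$. Lemma~\ref{l:apriori} with $\eta:=\eps\delta^2/128$ shows that $f\in\ell^2(\Z^d,m)$. As $y\notin\cD$, only those $x\in\cD$ which have a neighbor outside $\cD$ contribute to the left hand side of \eqref{e:coercive}, and each of them contributes at most $C\tau^{-2}m(x)\mathrm e^{2\eta\tau|x|}$. For large $K_1$, such a point satisfies $|x|\le K_1/\tau+1$ or $x\notin\cC_{3\delta/2}$. In both cases $m(x)\le C\mathrm e^{-4\eta\tau|x|}$. Hence,
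\[
\frac{\eps\tau}8\int_{|\xi|>t}M|f([\xi])|^2\dd\xi\le C\tau^{-2}\sum_{x\in\Z^d}\mathrm e^{-2\eta\tau|x|}\le C\tau^{-d-2}.
\]

If $t\le|\xi|\le t+1$ and $\xi/|\xi|\in\Theta$, then $4\mu(\xi)\le\sup_\Theta\rho^*+2\sqrt K/\tau+1$, so $M(\xi)\ge c$. For $t\ge K_1/\tau+\sqrt d$ we also have $[\xi]\in\cD$, and the statement follows. For smaller $t$ it is immediate from Lemma~\ref{l:apriori}.
\end{proof}

\section{Proofs of the results on the lattice}\label{s:proofs}

\subsection{Proof of the main theorem}
At infinite energy the amplitude counts shortest paths and does not depend on the potential. Subharmonicity carries this information to the real axis.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $J$ such that $I$ lies in the image of the interior of $J$ under $k\mapsto2d(1-\cos k)$. For $y\in Y$ let
\[
F_y(x,z):=z^{-1}\mathrm e^{\phi(x)}G_z(x,y)=z^{-n(x)-1}\mathrm e^{\beta\cdot x}G_z(x,y).
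\]
The graph distance of $x$ and $y$ is at least $n(x)$. By the Neumann series, $F_y(x,\cdot)$ is therefore holomorphic near $\cK\cap\{|z|<1\}$, including $z=0$. For large $N$ let $\Omega_N:=\{t\omega\mid N\le t\le2N,\ \omega\in\Theta\}$ and
\[
U_N(z):=\log\det\Big(\frac1N\int_{\Omega_N}F_y([\xi],z)\ov{F_{y'}([\xi],z)}\dd\xi\Big)_{y,y'\in Y}.
\]
By the Cauchy--Binet formula, the determinant is a finite sum of squared moduli of holomorphic functions. So, $U_N$ is subharmonic. We need three estimates which are uniform in $N$.

First, let $x\in\cC_{3\delta}$ be so large that $x-y$ has positive coordinates, and put $n=n(x)$. The leading term of the Neumann series and Stirling's formula give
\[
F_y(x,0)=d^{-n-1}\frac{n!}{\prod_j(x_j-y_j)!}\prod_j\theta_j^{x_j}
=(C_d+o(1))\,n^{-(d-1)/2}\prod_j\theta_j^{y_j-1/2}
\]
uniformly as $|x|\to\infty$, where $C_d>0$. So, the matrix in $U_N(0)$ converges to the Gram matrix in $L^2(\Theta)$ of the functions $C_d\,n(\omega)^{(1-d)/2}\prod_j\theta_j(\omega)^{y_j-1/2}$. These are linearly independent. Indeed, a nontrivial linear combination of the monomials $\prod_j\theta_j^{y_j}=\prod_j\xi_j^{y_j}$ is a nonzero rational function, homogeneous of degree zero, and vanishes only on a null set of directions. Hence, for large $N$,
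\begin{equation}\label{e:U1}
U_N(0)\ge-C .
\end{equation}
Second, Proposition~\ref{p:amplitude} and Hadamard's inequality yield
\begin{equation}\label{e:U2}
U_N(z)\le C+C\log(1/\tau),\qquad z\in\cK'.
\end{equation}
Third, let $z_N(k):=\mathrm e^{-1/N+\mathrm ik}$ with $k\in J$, and let $\mathbf G(z):=(G_z(y,y'))_{y,y'\in Y}$. For $z=z_N(k)$ we have $|\mathrm e^{\phi([\xi])}|\le C$ on $\Omega_N$ by Lemma~\ref{l:phase}~(b), and $\Im E\ge c/N$. The resolvent identity gives $\sum_xG_z(x,y)\ov{G_z(x,y')}=\Im G_z(y,y')/\Im E$. Thus,
\begin{equation}\label{e:U3}
U_N(z_N(k))\le C+\log\det\Im\mathbf G(z_N(k)).
\end{equation}

Let $\varpi$ be the harmonic measure of the interior of $\cK$ at $0$. Then
\[
-C\le U_N(0)\le\int_{\partial\cK}U_N(\mathrm e^{-1/N}z)\dd\varpi(z).
\]
Let $z',z''$ be the endpoints of the arc $\mathrm e^{\mathrm iJ}$. Off this arc, \eqref{e:U2} bounds the integrand by $C-C\log|(z-z')(z-z'')|$. This function is $\varpi$-integrable, since the logarithm is subharmonic, bounded above and finite at $0$. So, by \eqref{e:U3},
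\[
\int_J\log\det\Im\mathbf G(z_N(k))\dd\varpi(\mathrm e^{\mathrm ik})\ge-C .
\]
On the arc, $\varpi$ has a bounded density which is locally bounded below in the interior of $J$. Furthermore, $\Im\mathbf G$ is the Poisson integral of $\pi\nu_Y$. Therefore, $\Im\mathbf G(z_N(k))\to\pi\nu_Y'(2d(1-\cos k))$ for almost all $k$, and $\int_J\tr\Im\mathbf G(z_N(k))\dd k\le C$. The latter bound makes the positive parts of the integrands uniformly integrable. Now (a) follows from Fatou's lemma.

By (a), the matrix $\nu'_Y(E)$ has rank $\#Y$ for almost every $E\in[0,4d]$, and this rank is a lower bound for the multiplicity at $E$. Since $d\ge2$, the set $Y$ can be taken arbitrarily large. Outside $[0,4d]$ the spectrum is discrete. The same statements hold for $q=0$, and an absolutely continuous operator is determined up to unitary equivalence by its multiplicity function. This proves (b).
\end{proof}

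\subsection{Proofs of the corollaries and the example}

\begin{proof}[Proof of Corollary~\ref{c:super}]
By the ground state transform, see \cite[Section~4.2]{KPP}, we have $h_0\pm q\ge((L\pm q)u_\pm)/u_\pm$ as forms. The right hand side is nonnegative outside a finite set. So, $\cN$ is bounded and $S_\gamma(q)<\infty$ for all $\gamma>0$. If $\sigma(H)\subseteq[0,4d]$, then $S_\gamma(q)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:osc}]
We may assume $p>d/2$.

(a) Summation by parts gives
\begin{equation}\label{e:div}
|q(f)|\le\tfrac12h_0(f)+W_1(f),\qquad W_1:=|q_0|+\sum_j\big(Q_j^2+Q_j(\cdot-e_j)^2\big)\in\ell^p .
\end{equation}
Hence, $L\pm q\ge\frac12L-W_1$, and we argue as in Lieb--Thirring \cite{LT}. For $d/2<r<p$, the Birman--Schwinger principle and the Kato--Seiler--Simon inequality yield $\cN(\eps)\le C\eps^{d/2-r}\sum_x(W_1(x)-\eps/2)_+^r$. Integrating over $\eps$ gives $S_{p-d/2}(q)\le C\sum_xW_1(x)^p<\infty$.

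(b) There is $g$ with $Lg=1_{\{0\}}$ whose differences $g_j:=g-g(\cdot+e_j)$ are $O((1+|x|)^{1-d})$, see \cite[Chapter~4]{LL}. In particular, $g_j^2\in\ell^s$ for all $s>1$. For $p<p'<d$, Young's inequality gives $g_j^2*u^2\in\ell^{p'}$. So, the series $Q_j:=g_j*q$ converges in mean square at every point, and by the Marcinkiewicz--Zygmund inequality
\[
\mathbb E\sum_x|Q_j(x)|^{2p'}\le C\sum_x(g_j^2*u^2)(x)^{p'}<\infty .
\]
Since $q=\sum_j(Q_j-Q_j(\cdot-e_j))$, part (a) applies almost surely.
\end{proof}

The following example is of Wigner--von Neumann type, with the parabolic profile used by Ionescu and Jerison \cite{IJ}.

\begin{proof}[Proof of Proposition~\ref{p:embedded}]
Let $x_\perp$ be the component of $x$ orthogonal to $\mathbf 1$. For $K\ge1$ put
\[
\Lambda:=(K^4+n^2+|x_\perp|^4)^{1/4},\qquad g:=\Lambda^{-d-1},\qquad q_1:=\frac1g\sum_j\big(g(\cdot+e_j)-g(\cdot-e_j)\big),
\]
and $q:=(-1)^nq_1$. Note that $\sum_x\Lambda^{-s}<\infty$ for $s>d+1$. A direct computation shows that $\psi:=(-1)^{\lfloor n/2\rfloor}g\in\ell^2$ solves $H\psi=2d\psi$.

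Each derivative of $g$ gains a factor $\Lambda^{-1}$, and a derivative in direction $\mathbf 1$ gains $\Lambda^{-2}$, uniformly in $K$. By Taylor's formula, $q_1=O(\Lambda^{-2})$ and $\nabla q_1=O(\Lambda^{-3})$. So, $q=q_0+Q_1-Q_1(\cdot-e_1)$ with $Q_1:=q/2$ and $q_0=O(\Lambda^{-3})$, and \eqref{e:div} holds with $W_1\le C\Lambda^{-3}$. Since $3d/2>d+1$, we have $\|W_1\|_{d/2}\to0$ as $K\to\infty$. By the Sobolev inequality $\|f\|_{2d/(d-2)}^2\le Ch_0(f)$, we get $L\pm q\ge0$ for large $K$. Thus, $\sigma(H)\subseteq[0,4d]$, with equality by Theorem~\ref{t:main}.
\end{proof}

\section{The Euclidean case and the critical exponent}\label{s:euclid}

In $\R^d$ the upper bound for the Green function is much simpler. On the other hand, there is no counting of paths, and the lower bound comes from a positive solution instead.

\begin{thm}[Critical exponent]\label{t:euclid}
Let $d\ge2$.
\begin{itemize}
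\item[(a)] Let $q$ be a bounded real function on $\R^d$ such that $\tr(-\Delta+q)_-^\gamma+\tr(-\Delta-q)_-^\gamma<\infty$ for some $0<\gamma<d/2$. Then the spectral measure $\nu$ of $H=-\Delta+q$ for $g:=1_{B_1(0)}$ satisfies $\int_I\log\nu'>-\infty$ for all compact intervals $I\subset(0,\infty)$. In particular, $[0,\infty)$ is an essential support of the absolutely continuous spectrum.
\item[(b)] There is a smooth bounded real $q$ with $S_{d/2}(q)<\infty$ such that $-\Delta+q$ has no absolutely continuous spectrum.
\end{itemize}
\end{thm}

\begin{proof}
(a) Fix $0<k_1<k_2$. Let $\mathcal T$ be the closed triangle with vertices $-\mathrm ik_1$, $-\mathrm ik_2$ and $2s_0+\mathrm i(k_1+k_2)/2$. It contains $s_0>0$ in its interior. If $s_0$ is large, then all $s\in\mathcal T+[0,1]$ with $\tau:=\Re s>0$ satisfy $|s|\ge c$, and $u_s:=(H+s^2)^{-1}g$ has norm at most $C/\tau$. Define $\rho$ by \eqref{e:rho}, with $K$ such that $K|s|^2\ge C_0$ for all these $s$. We consider the subharmonic functions
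\[
U_N(s):=\log\Big(\frac1N\int_{N\le|\xi|\le2N}|\mathrm e^{s\rho}u_s|^2\dd\xi\Big).
\]

\emph{Upper bound.} Let $\chi:=\min\{\rho,t\}$, $f:=\mathrm e^{\tau\chi}u_s$ and $j:=\Im(\ov f\nabla f)$. We multiply $(H+s^2)u_s=g$ by $\ov s\,\mathrm e^{2\tau\chi}\ov{u_s}$, integrate, and take real parts. This gives
\[
\tau\int\Big(|\nabla f|^2+q|f|^2+2(\Im s)\nabla\chi\cdot j+(|s|^2-\tau^2|\nabla\chi|^2)|f|^2\Big)\dd\xi\le\frac C\tau .
\]
We use $|\nabla f|^2=|\nabla|f||^2+|j|^2/|f|^2$, complete the square in $j$, and apply \eqref{e:form} to $|f|$. Then
\[
\int\big(|s|^2(1-|\nabla\chi|^2)-W\big)|f|^2\dd\xi\le C\tau^{-2}.
\]
The bracket is at least $\frac78|s|^21_{\{\rho>t\}}$, up to a bounded error on the compact set $\{K\ell^{-2}\ge1/8\}$. Hence, $\int_{\rho>t}|u_s|^2\le C\tau^{-2}\mathrm e^{-2\tau t}$ for all $t\ge0$. Summing over $t=0,\dots,2N$ yields
\[
U_N(s)\le C+2\log(1/\tau).
\]

\emph{Lower bound.} The function $u_{s_0}$ is strictly positive and belongs to $C^1\cap H^2_{\mathrm{loc}}$. With $r=|\xi|$, the functions $\psi:=\log u_{s_0}+s_0r$ and $\Psi:=\psi+\frac{d-1}2\log r$ satisfy
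\[
2s_0\partial_r\Psi=\Delta\psi+|\nabla\psi|^2-q,\qquad r>1.
\]
Let $\ph(r)$ be the piecewise linear function which equals $1$ on $[3,N]$ and vanishes outside $[2,2N]$, and let $f:=r^{(1-d)/2}\ph$. Integration by parts and \eqref{e:form} give
\[
2s_0\int f^2\partial_r\Psi\dd\xi\ge-h_0(f)-q(f)\ge-2h_0(f)-W(f)\ge-C .
\]
Here $W(f)\le\int_{r>2}Wr^{1-d}\dd\xi$ is finite by H\"older's inequality, since $W\in L^p$ with $p<d$. After integrating by parts in $r$, this says that $\Psi(r\omega)$ has mean at least $-C$ when $\omega$ is uniform on $\Sp$ and $r\in[N,2N]$ has the probability density $-(\ph^2)'\le2/N$. Since $r^{d-1}|\mathrm e^{s_0\rho}u_{s_0}|^2\ge\exp(2\Psi-2s_0\rho^*(\omega))$, Jensen's inequality and Lemma~\ref{l:rays} yield $U_N(s_0)\ge-C$.

\emph{Conclusion.} For $s=1/N-\mathrm ik$ with $k\in[k_1,k_2]$, we have $\Im(-s^2)=2k/N$. So, the resolvent identity gives $U_N(s)\le C+\log\Im\langle u_s,g\rangle$. We now have the analogues of \eqref{e:U1}--\eqref{e:U3}. The argument following \eqref{e:U3}, applied to $U_N(s+1/N)$ and the harmonic measure of $\mathcal T$ at $s_0$, shows that $\int_I\log\nu'>-\infty$ for compact $I\subset(k_1^2,k_2^2)$.

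\medskip

(b) Let $0\ne F\in C_c^\infty(0,1)$ be real, let $a_n:=(n\log n)^{-1/2}$, and let $X_n$ be independent uniform signs. We put
\[
Q(r):=\sum_{n\ge2}a_nX_nF(r-n),\qquad q(\xi):=Q'(|\xi|).
\]
Since $q=\operatorname{div}(Q\,\xi/r)-(d-1)Q/r$, we have $-\Delta\pm q\ge-\frac12\Delta-W_1$ with $W_1\le C1_{\{r\ge2\}}/(r\log r)$. As $d\ge2$, the Lieb--Thirring inequality \cite{LT} gives $S_{d/2}(q)\le C\int W_1^d<\infty$.

We decompose $H$ in spherical harmonics. Neither a Dirichlet condition at $r=1$ nor the centrifugal term, which is integrable on $(1,\infty)$, affects the absolutely continuous spectrum. So, it suffices to consider $-\mathrm d^2/\mathrm dr^2+Q'$ on $(1,\infty)$. By Last and Simon \cite{LS}, its absolutely continuous spectrum is supported on the energies at which the squared norms of the transfer matrices have Ces\`aro means with finite lower limit. We show by the method of Kiselev, Last and Simon \cite{KLS} that these energies almost surely form a null set.

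Fix $k>0$ such that $\mathrm e^{4\mathrm ik}\ne1$ and $b:=\frac{\mathrm i}{2k}\int F'(r)\mathrm e^{-2\mathrm ikr}\dd r\neq0$. This excludes only countably many $k$. Let $u\ne0$ be a real solution at energy $k^2$ with fixed initial data, and let $Z:=(u'/k+\mathrm iu)\mathrm e^{-\mathrm ikr}$. Then $Z'=\frac{Q'}{2\mathrm ik}(Z-\mathrm e^{-2\mathrm ikr}\ov Z)$. Therefore,
\[
\frac{Z(n+1)}{Z(n)}=A(a_nX_n)+B(a_nX_n)\zeta_n,\qquad\zeta_n:=\mathrm e^{-2\mathrm ikn}\,\frac{\ov{Z(n)}}{Z(n)},
\]
with analytic functions $A,B$ satisfying $|A|^2-|B|^2=1$ on $\R$, $A(0)=1$, $B(0)=0$ and $B'(0)=b$. So, for some constant $b_1$,
\[
\log\Big|\frac{Z(n+1)}{Z(n)}\Big|=\frac{|b|^2}2a_n^2+a_nX_n\Re(b\zeta_n)+a_n^2\Re\Big(b_1\zeta_n-\frac{b^2}2\zeta_n^2\Big)+O(a_n^3).
\]
We have $\sum a_n^2=\infty$ and $\sum a_n^3<\infty$. The second terms are martingale differences, so their sum over $n\le N$ is almost surely $o(\sum_{n\le N}a_n^2)$. Since $\zeta_{n+1}=\mathrm e^{-2\mathrm ik}\zeta_n+O(a_n)$, summation by parts shows that the third terms have bounded partial sums. Hence, $|Z(r)|\to\infty$ almost surely. By Fubini's theorem, almost every choice of signs has this property for almost every $k$, which completes the proof.
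\end{proof}

\end{document}
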